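\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\N}{\mathbf N}
\newcommand{\TT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
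\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\Qab}{\Q^{\rm ab}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}

\title[The Frey--Jarden conjecture for almost all curves]
{The Frey--Jarden conjecture for almost all elliptic curves over a totally real field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Frey--Jarden conjecture predicts that an elliptic curve over a number
field $F$ has infinite rank over $F\Qab$. Im and Larsen established this over
quadratic fields when $j\ne0,1728$, and for certain curves over cubic and
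quartic fields. We prove it for a density-one set of elliptic curves over every
totally real field. For each of these curves, a positive density of
\emph{rational} primes give quadratic twists of analytic rank one, and likewise
of analytic rank zero.

Reducing Heegner points at a fixed inert prime gives a ternary theta series.
After division by a power of two, it becomes a Hilbert modular form of weight
two modulo $2$. The difficulty is that the rational integers are a very thin
set of indices for such a form. We find odd coefficients at rational primes by
applying tensor induction to the Galois representation that governs the
coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Frey--Jarden problem}
Does an elliptic curve over a number field acquire infinitely many independent
points once all roots of unity are adjoined? Frey and Jarden showed in 1974 that
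curves over $\Q$ do, and asked the same of every non-zero abelian variety over
$\Q$ \cite{FJ}. The affirmative answer is known as the Frey--Jarden conjecture.
For the Weil restriction of an elliptic curve $E/F$ it reads
\begin{equation}\label{eq:FJ}
 \operatorname{rank}E(F\Qab)=\infty .
\end{equation}
This is Question~1 of Im and Larsen \cite{IL}. We prove \eqref{eq:FJ} for almost
all $E$ over any totally real field. For instance, the curve
\begin{equation}\label{eq:example}
 y^2+y=x^3+(\zeta_{11}+\zeta_{11}^{-1})\,x
\end{equation}
has infinite rank over $\Qab$.

Let $F$ be totally real of degree $n\ge2$, with Galois closure $\widetilde F$.
We say that $E/F$ has \emph{independent $2$-torsion} if the $2$-torsion points
of its $n$ conjugates generate an extension of $\widetilde F$ of the largest
possible degree, $6^n$. Write $E^{(a)}$ for the quadratic twist by
$a\in F^\times$. Its $L$-function is taken over $F$ and has centre $s=1$.

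\begin{theorem}\label{thm:main}
Let $E/F$ be a modular elliptic curve of conductor $\fn$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $E$ has independent $2$-torsion;
\item $n$ is odd, or the norm of $\fn$ is not a square.
\end{enumerate}
Then for each $r\in\{0,1\}$ there are a sign $\epsilon$ and a set of rational
primes $\ell$ of positive density for which
\[
 \ord_{s=1}L(s,E^{(\epsilon\ell)})=r .
\]
\end{theorem}

Both (a) and (b) hold if $E(F)[2]=0$ and some odd prime unramified in $F$
divides the norm of the discriminant exactly once
(Lemma~\ref{lem:criterion}). To count curves, take the equations
$y^2=x^3+ax+b$ with $a,b\in\cO_F$, with $|a|\le X^2$ and $|b|\le X^3$ at every
real place, and let $X\to\infty$.

\begin{theorem}\label{thm:FJ}
Every curve as in Theorem~\ref{thm:main} has infinite rank over $F\Qab$, and
these curves have density one. In particular, almost all elliptic curves over a
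given real abelian field have infinite rank over $\Qab$.
\end{theorem}

\begin{corollary}\label{cor:weil}
Let $E,r,\epsilon,\ell$ be as in Theorem~\ref{thm:main}. Then
$E^{(\epsilon\ell)}/F$ has rank $r$ and finite Tate--Shafarevich group. The Weil
restriction $\mathcal A=\operatorname{Res}_{F/\Q}E$ is $\Q$-simple and has
infinite rank over $\Qab$. Rational points are Zariski dense on the Kummer
variety $\mathcal A/\{\pm1\}$.
\end{corollary}

These results do not prove \eqref{eq:FJ} for every curve. The method says
nothing about curves with a point of order two over $F$, or about fields that
are not totally real.

\subsection{Earlier work}

\subsubsection{Geometric constructions}
Points over $\Qab$ have mostly been obtained by specializing abelian covers of
the line, as in the work of Rosen--Wong \cite{RW} and Petersen \cite{Pe}. Im and
Larsen \cite{IL} proved \eqref{eq:FJ} for quadratic $F$ and $j(E)\ne0,1728$, for
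Legendre curves whose parameter generates a cubic field, and for some Legendre
curves over quartic fields. For abelian $F$ of odd degree, Kobayashi \cite{Ko}
deduced \eqref{eq:FJ} from conjectures on Hasse--Weil $L$-functions, including
that of Birch and Swinnerton-Dyer. Theorem~\ref{thm:FJ} makes this conclusion
unconditional for modular curves with independent $2$-torsion.

\subsubsection{Quadratic twists and congruences}
Friedberg and Hoffstein \cite{FH} produce twists of analytic rank zero and one
by elements of $F^\times$, but cannot place those elements in $\Q^\times$.
Viewed over $\Q$, the function $L(s,E)$ has degree $2n$, and the double
Dirichlet series method for quadratic twists is obstructed from degree four on;
see \cite[\S1.1]{Di}. For elliptic curves over $\Q$, Goldfeld's conjecture has
been announced by OpenAI \cite{OA}; see also \cite{BT}, and \cite{KrL} for
earlier results from congruences of Heegner points. Diaconu \cite{Di} derives
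consequences for products of such curves and for their base changes to
multiquadratic fields. These results concern $L$-functions that factor into
pieces of degree two over $\Q$.

Several ideas below come from elsewhere. Ono and Skinner \cite{OS} multiplied a
form of half-integral weight by a theta series congruent to $1$ modulo $2$, and
then applied Galois representations. The detection of Heegner points by
supersingular reduction goes back to Jochnowitz and was developed in
\cite{BD,Co,Va}. The link between special points and ternary theta series is due
to Gross \cite{Gr}. Over $\Q$ these ideas are combined in \cite{OA}, where
reduced Heegner points are read as theta coefficients and normalized by their
least valuation. Sections~\ref{sec:ss} and~\ref{sec:theta} carry out such a
construction over $F$, without using any result of that preprint. The new step
is the passage to rational indices in Sections~\ref{sec:galois}
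and~\ref{sec:tensor}.

\subsection{Outline of the proof}

\subsubsection{The Heegner points}
We choose a twist $A=E^{(-\epsilon\alpha)}$ of analytic rank $1-r$. For totally
positive $\nu$ and $K_\nu=F(\sqrt{-\alpha\nu})$ one has
\begin{equation}\label{eq:factor}
 L(s,A/K_\nu)=L(s,A)\,L(s,E^{(\epsilon\nu)}).
\end{equation}
So we need a non-torsion Heegner point in $A(K_\ell)$. We start from one in
$A(K_{\nu_0})$, where $\nu_0\in F$ need not be rational, and fix an inert prime
at which its reduction has even order.

\subsubsection{The Galois representation}
The reductions at this prime, for varying $\nu$, are coefficients of a theta
series. We divide by the largest common power of two. The parities of the
resulting coefficients are governed by a representation
$\rho:G_F\to\GL_2(R)$ over a finite $\F_2$-algebra $R$. This ring may have
nilpotents, and we do not determine it. However, the Hecke relations for Heegner
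points force
\begin{equation}\label{eq:intro-relation}
 (\tr\rho(g))^2=\det\rho(g)\cdot\tr(g\mid E[2]).
\end{equation}

\subsubsection{Tensor induction}
The coefficient at a rational prime sees only the trace of the tensor product of
all $n$ conjugates of $\rho$. By \eqref{eq:intro-relation}, $\rho(g)^3$ is
scalar whenever $g$ has order three on $E[2]$. Take an element acting as a
transposition on $E[2]$ and with order three on the other conjugates. Its cube
then acts on a single tensor factor. This recovers enough of $\rho$ to move an
odd coefficient to a rational prime.

\subsection{Further questions}
Our argument gives no explicit value for the density of primes. It would also be
of interest to weaken (a) to the condition that the conjugates of $E$ be
pairwise geometrically non-isogenous.

\subsection{Organization}
Sections~\ref{sec:aux} and~\ref{sec:heegner} construct the Heegner points, and
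Section~\ref{sec:ss} computes their reductions. Sections~\ref{sec:theta}
and~\ref{sec:galois} lead to \eqref{eq:intro-relation}.
Section~\ref{sec:tensor} finds the rational primes, and
Section~\ref{sec:proofs} deduces the results above. The appendix treats
\eqref{eq:example}.

\subsection{Notation and conventions}
Put $\cO=\cO_F$. We write $\A$ and $\A_f$ for the adeles and finite adeles of
$F$, $\N$ for the absolute norm, and $\nu\gg0$ for total positivity. Frobenius
elements are arithmetic. For a finite place $v$, with maximal ideal
$\fp_v\subset\cO_v$, put
\[
 W_v=1+4\fp_v .
\]
This open subgroup of $\cO_v^\times$ does not contain $-1$. Its subgroup of
squares is denoted $W_v^2$. For a quaternion algebra $B$, the reduced norm is
$\nr$ and the trace-zero subspace is $B^0$.

Until Section~\ref{sec:proofs}, fix $E$ and $r$ as in Theorem~\ref{thm:main}.
Let $\bar\rho:G_F\to\GL_2(\F_2)\simeq S_3$ be the action on $E[2]$. It is
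surjective and is shared by all quadratic twists of $E$. Its trace is $1$
exactly on the elements of order three. The curve has no complex multiplication,
because $S_3^n$ has no abelian subgroup of index at most two.

\part{Heegner points and their reductions}

\section{The auxiliary twist}\label{sec:aux}
In this section we choose the curve $A$ and a first index $\nu_0$ at which
\eqref{eq:factor} has a simple zero (Proposition~\ref{prop:aux}).

\subsection{Root numbers}
Let $E'/F$ be modular, with automorphic representation $\pi$ and root number
$w(E')$. For a quadratic idele class character $\eta$, put
\[
 \Sigma(E',\eta)=\{v:\varepsilon(\tfrac12,\pi_v)\,
 \varepsilon(\tfrac12,\pi_v\otimes\eta_v)\ne\eta_v(-1)\}.
\]
Then $w(E')w(E'\otimes\eta)=(-1)^{\#\Sigma(E',\eta)}$. A real place belongs to
this set exactly when $\eta_v\ne1$. A finite place can belong to it only if
$\eta_v\ne1$ and $\pi_v$ is square-integrable. If $\eta$ is unramified at the
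primes dividing $\fn$, then
\begin{equation}\label{eq:sign}
 w(E\otimes\eta)=w(E)\,\eta_\infty(-1)\,\eta(\fn).
\end{equation}

We use \cite[Theorem~B]{FH} in the following form. Given $\eta$ and a finite set
of places containing the real and the bad places, there are infinitely many
quadratic $\eta'$, equal to $\eta$ at these places, such that $E\otimes\eta'$
has analytic rank $0$ if $w(E\otimes\eta)=1$, and analytic rank $1$ if
$w(E\otimes\eta)=-1$.

\subsection{Choosing $A$ and $\nu_0$}

\begin{proposition}\label{prop:aux}
There are a sign $\epsilon$, a rational prime $\ell_0$ and totally positive
$\alpha,\nu_0\in F$ with the following properties. Put
$A=E^{(-\epsilon\alpha)}$. Let $S_0$ consist of the primes dividing
$2\operatorname{disc}(F)\fn$ and those at which $\alpha$ is not a unit.
\begin{enumerate}
\item For $v\in S_0$, one has $v\nmid\ell_0$ and $\nu_0\in\ell_0W_v^2$.
\item $A$ has analytic rank $1-r$, and $E^{(\epsilon\nu_0)}$ has analytic rank
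$r$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a prime $\ell_0\nmid2\operatorname{disc}(F)\N\fn$, put
$\epsilon=(\frac{-1}{\ell_0})$, and let $\chi$ be the character of
$F(\sqrt{\epsilon\ell_0})$. By \eqref{eq:sign},
\[
 w(E\otimes\chi)=w(E)\left(\frac{(-1)^n\N\fn}{\ell_0}\right).
\]
By (b) we can choose $\ell_0$ so that this equals $(-1)^r$.

Take a quadratic character $\eta$ that is trivial at the places above $\ell_0$
and differs from $\chi$ at every real place. If $n$ is odd, require
$\eta_v=\chi_v$ for all $v\mid\fn$. If $n$ is even, some prime has odd exponent
in $\fn$. Let $\eta_v/\chi_v$ be the non-trivial unramified quadratic character
at that prime, and require $\eta_v=\chi_v$ at the other $v\mid\fn$. In both
cases $w(E\otimes\eta)=(-1)^{1-r}$. By \cite{FH} we may assume that
$E\otimes\eta$ has analytic rank $1-r$. The field of $\eta$ is
$F(\sqrt{-\epsilon\alpha})$ for some $\alpha\gg0$ that is a unit above $\ell_0$.

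A second application of \cite{FH}, to $\chi$, gives $\nu_0\gg0$ satisfying (ii)
and lying in $\ell_0F_v^{\times2}$ for $v\in S_0$. By weak approximation,
multiplying $\nu_0$ by a square gives (i).
\end{proof}

Fix these data. Let $\eta_\nu$ be the character of
$K_\nu=F(\sqrt{-\alpha\nu})$, and put
\[
 \cN_0=\{\nu\in F:\nu\gg0,\ \nu\in\nu_0W_v^2\text{ for }v\in S_0\}.
\]
The curve $A$ has good reduction outside $S_0$. Hence
$\Sigma=\Sigma(A,\eta_\nu)$ is independent of $\nu\in\cN_0$. This set has odd
cardinality and contains all real places, and its finite places lie in $S_0$.
We write $a_v$ for the Frobenius trace of $A$ at $v\notin S_0$.

\section{A family of Heegner points}\label{sec:heegner}
We now attach Heegner points to all $\nu\in\cN_0$, using one parametrization of
$A$. The point at $\nu_0$ will have infinite order
(Proposition~\ref{prop:heegner}).

\subsection{The Shimura curve}
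Fix a real place $\tau$. Let $B$ be the quaternion algebra ramified at
$\Sigma\setminus\{\tau\}$, with a maximal order $\cO_B$, and put
$G=B^\times/F^\times$. For open compact $U\subset G(\A_f)$, the Shimura curve
$X_U/F$ has complex points
\[
 X_U(\C)=G(F)\backslash(\C\setminus\mathbf R)\times G(\A_f)/U .
\]
Let $\pi_A$ be the $\Q$-vector space of morphisms from this tower to $A$,
normalized by the Hodge class \cite[\S1.2]{YZZ}. It is a rational model of the
Jacquet--Langlands transfer of the representation attached to $A$.

A \emph{CM pair of index $\nu\in\cN_0$} is a pair $(x,z)$ in which $x\in B^0$
has norm $\alpha\nu$ and $z\in\C\setminus\mathbf R$ is fixed by $x$. Such pairs
exist, since no place of $\Sigma$ splits in $K_\nu$. Let
$T_x=F(x)^\times/F^\times$ be the centralizer of $x$ in $G$. By Shimura
reciprocity, $G_{K_\nu}$ acts on the points $[z,g]$ through left translation by
$T_x(\A_f)$. Put
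\[
 \mathcal P_{x,z}(f)=\int_{T_x(F)\backslash T_x(\A_f)}f([z,t])\,dt
 \in A(K_\nu)\otimes\Q\qquad(f\in\pi_A),
\]
where the measure has mass one. We use the Gross--Zagier formula of
Yuan--Zhang--Zhang together with the theorem of Tunnell and Saito.

\begin{theorem}[{\cite[Theorems~1.2 and~1.3]{YZZ}}]\label{thm:YZZ}
The map $\mathcal P_{x,z}$ is non-zero if and only if $L(s,A/K_\nu)$ has a
simple zero at $s=1$.
\end{theorem}

\subsection{The tree at a good prime}
For $v\notin S_0$, let $U_v$ be the image of $\cO_{B,v}^\times$ in $G(F_v)$, and
put $L_v=\cO_{B,v}\cap B_v^0$. The set $G(F_v)/U_v$ is the Bruhat--Tits tree,
and the Hecke operator $\mathsf T_v$ is its adjacency operator.

Let $x\in B_v^0$ have non-zero norm. The \emph{depth} of a vertex $gU_v$ is the
conductor exponent of the order $F_v[x]\cap g\cO_{B,v}g^{-1}$. We recall the
standard picture. The vertices of depth zero form a point, an edge or a line,
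according as $F_v[x]$ is inert, ramified or split. Depth is the distance from
this set, and $T_x(F_v)$ is transitive on the vertices of each depth. Let
$\mathbf 1_j$ be the indicator function of the vertices of depth at most $j$.

\begin{lemma}\label{lem:tree}
\begin{enumerate}
\item If $\ord_v\nr(x)\in\{2e,2e+1\}$, then $g^{-1}xg\in\fp_v^{e-j}L_v$ exactly
when $gU_v$ has depth at most $j$.
\item A $T_x(F_v)$-invariant eigenfunction of $\mathsf T_v$, with values in a
$\Q$-vector space, is zero if it vanishes in depth zero.
\item If $\nr(x)$ is a unit, then
$\mathsf T_v\mathbf 1_0=\mathbf 1_1\pm\mathbf 1_0$, with the plus sign exactly
in the split case.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer. Since $v$ is odd, $\varpi^{-e}x$ generates the
maximal order of $F_v[x]$, which gives (i). Every vertex of depth $j$ has a
neighbour of depth $j+1$ and none of greater depth, so (ii) follows by
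induction. In (iii), a vertex of depth one has one neighbour of depth zero. A
vertex of depth zero has two such neighbours in the split case and none in the
inert case.
\end{proof}

\subsection{The test vector and the points}
Fix a CM pair $(x_0,z_0)$ of index $\nu_0$. By Theorem~\ref{thm:YZZ},
$\mathcal P_{x_0,z_0}\ne0$. The space $\pi_A$ is spanned by vectors $gf$, where
$f$ is fixed by $\prod_{v\notin S_0}U_v$ and $g$ has trivial components at
$S_0$. Choose such $f$ and $g_0$ with $\mathcal P_{x_0,z_0}(g_0f)\ne0$. Applying
Lemma~\ref{lem:tree}(ii) at finitely many places, we may assume that $g_0$ has
depth zero for $x_0$ at every $v\notin S_0$.

For $v\in S_0$ choose a small torsion-free open compact subgroup $U_v$ fixing
$f$, and put $U=\prod_vU_v$. The group of $F$-morphisms $X_U\to A$ is finitely
generated. After multiplying $f$ by a positive integer, we may therefore assume
that it is a morphism and that
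\begin{equation}\label{eq:eigen}
 \mathsf T_vf=a_vf\qquad(v\notin S_0)
\end{equation}
holds exactly. For $v\in S_0$ put
\[
 \Omega_v=\{wu^{-1}x_0u:w\in W_v,\ u\in U_v\}\subset B_v^0 .
\]
This set is compact, and it is open because $F_vx_0+[B_v,x_0]=B_v^0$. For a
fractional ideal $\fb$ prime to $S_0$, put
\[
 \Omega(\fb)=\prod_{v\in S_0}\Omega_v\times\prod_{v\notin S_0}\fb^{-1}L_v .
\]

\begin{definition}
For a CM pair $(x,z)$ of index $\nu$, set
\[
 P(x,z,\fb)=\sum_{\substack{g\in T_x(F)\backslash G(\A_f)/U\\
 g^{-1}xg\in\Omega(\fb)}}f([z,g]).
\]
\end{definition}

The index set is a finite union of finite $T_x(\A_f)$-orbits, so
$P(x,z,\fb)\in A(K_\nu)$. The point is unchanged when $(x,z)$ is moved by
$G(F)$. Let $\fb_0$ be the fractional ideal for which $\nu_0\fb_0^2$ is integral
and square-free, and put $P_0=P(x_0,z_0,\fb_0)$.

\begin{proposition}\label{prop:heegner}
The point $P_0$ has infinite order. If $P(x,z,\fb)$ has infinite order for a
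pair of index $\nu$, then $E^{(\epsilon\nu)}$ has analytic rank $r$.
\end{proposition}

\begin{proof}
Let $v\in S_0$. An equation $g^{-1}x_0g=wu^{-1}x_0u$ gives $w^2=1$ on taking
norms. Hence $w=1$ and $g\in T_{x_0}(F_v)U_v$. For $v\notin S_0$, the condition
$g^{-1}x_0g\in\fb_0^{-1}L_v$ means that $g$ has depth zero. Thus $P_0$ is the
sum over the single orbit of $g_0$, and is a positive multiple of
$\mathcal P_{x_0,z_0}(g_0f)$.

In general, $P(x,z,\fb)$ is a linear combination of values of
$\mathcal P_{x,z}$. The second assertion follows from Theorem~\ref{thm:YZZ} and
\eqref{eq:factor}.
\end{proof}

\section{The supersingular fibre}\label{sec:ss}
We choose a prime $\fp$ that detects $P_0$. We then express the reductions of
the Heegner points at $\fp$ through representation numbers of ternary quadratic
forms (Proposition~\ref{prop:theta}).

\subsection{Choosing the prime $\fp$}

\begin{lemma}\label{lem:prime}
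There are infinitely many degree-one primes of $F$, inert in $K_{\nu_0}$, at
which the reduction of $P_0$ has even order.
\end{lemma}

\begin{proof}
Write $K=K_{\nu_0}$ and let $c\in G_F$ be a complex conjugation. For some sign
$s$, the point $Y=P_0+s\,cP_0$ has infinite order, and $cY=sY$. Choose
compatible points $Y_N$ with $2^NY_N=Y$. They define a Kummer cocycle
$\delta:G_K\to T_2A$ whose class in $H^1(K,V_2A)$ is non-zero.

Put $L=K(A[2^\infty])$. The group $\Gal(L/K)$ contains a non-trivial homothety
\cite{Se}, so $H^1(\Gal(L/K),V_2A)=0$. Hence $\delta|_{G_L}$ is a non-zero
homomorphism. Its image is $G_F$-stable, and $V_2A$ is irreducible, so the image
spans $V_2A$. Since $c$ has both eigenvalues $\pm1$, some $u\in G_L$ satisfies
$(1+sc)\delta(u)\ne0$. For $\sigma=cu$ we get $\sigma^2\in G_L$ and
\[
 \delta(\sigma^2)=\delta(cuc^{-1})+\delta(u)=(1+sc)\delta(u)
 \not\equiv0\pmod{2^N}
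\]
for large $N$.

By Chebotarev's theorem, infinitely many degree-one primes have Frobenius
$\sigma$ in the extension $K(A[2^N],Y_N)/F$. They are inert in $K$. At such a
prime outside $S_0$, the square of Frobenius fixes $A[2^N]$ and moves the
reduction of $Y_N$. The reduction of $Y$ is therefore not divisible by $2^N$
over the residue field of $K$, so it has even order. It is obtained from the
reduction of $P_0$ by applying $1+s\Fr$, so the latter has even order too.
\end{proof}

Fix such a prime $\fp$, at which $\nu_0$ is a unit, and whose residue
characteristic lies below no prime of $S_0$. Put
\[
 S=S_0\cup\{\fp\},\qquad \cN=\{\nu\in\cN_0:\nu\in\nu_0W_\fp^2\}.
\]
For $\nu\in\cN$, the prime $\fp$ is inert in $K_\nu$. From now on $\fb$ denotes
a fractional ideal prime to $S$. Let $\kappa_2$ be the quadratic extension of
the residue field at $\fp$, and put $M=A(\kappa_2)\otimes\Z_2$. A point of
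$A(\kappa_2)$ has even order exactly when its image in $M$ is non-zero.

\subsection{Reduction of CM points}
Let $D$ be the totally definite quaternion algebra ramified at
$\Sigma\cup\{\fp\}$. A superscript $\fp$ means that the component at $\fp$ is
omitted. Put $\cG=G(\A_f^\fp)$.

We use the following description, due to Carayol \cite[\S\S5, 11]{Ca1}; see also
\cite[\S3]{CV}. These references treat $B^\times$, and we have divided by the
centre. As $U^\fp$ shrinks, the curves $X_U$ have smooth proper models at $\fp$,
and the right action of $\cG$ extends to this tower of models. For a suitable
identification $D\otimes\A_f^\fp=B\otimes\A_f^\fp$, the supersingular points are
given $\cG$-equivariantly by
\begin{equation}\label{eq:ss}
 (D^\times/F^\times)\backslash(\Z/2\Z\times\cG)/U^\fp .
\end{equation}
Here $D^\times$ acts on $\Z/2\Z$ through $\ord_\fp\circ\nr$, and Frobenius acts
by adding $1$. A point with CM by a field in which $\fp$ is inert has
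supersingular reduction.

Let $\Gamma\subset D^\times/F^\times$ be the index-two subgroup on which
$\ord_\fp\circ\nr$ is even. It is discrete in $\cG$. It acts freely on
$\cG/U^\fp$, since its stabilizers are finite and torsion-free. The set
\eqref{eq:ss} equals $\Gamma\backslash\cG/U^\fp$.

By the N\'eron mapping property, $f$ extends to the model. Let $\psi(g)\in M$ be
its value at the supersingular point $(0,g)$. Then
\begin{equation}\label{eq:psi}
 \psi(\gamma g)=\Fr^{\ord_\fp\nr(\gamma)}\psi(g)\quad(\gamma\in D^\times),
 \qquad \mathsf T_v\psi=a_v\psi\quad(v\notin S),
\end{equation}
the second identity coming from \eqref{eq:eigen}. For $y\in D^0$ of norm
$\alpha\nu$ with $\nu\in\cN$, the group $T_y(F)=F(y)^\times/F^\times$ lies in
$\Gamma$. Put
\[
 \Theta(y,\fb)=\sum_{\substack{g\in T_y(F)\backslash\cG/U^\fp\\
 g^{-1}yg\in\Omega^\fp(\fb)}}\psi(g)\in M .
\]

\begin{lemma}\label{lem:reduction}
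Let $(x,z)$ be a CM pair of index $\nu\in\cN$. There is $y\in D^0$ of norm
$\alpha\nu$ such that the image of $P(x,z,\fb)$ in $M$ is $\Theta(y,\fb)$.
\end{lemma}

\begin{proof}
Moving the pair by $G(F)$, we may assume $x\in L_\fp$. The standard vertex is
then the only vertex of depth zero at $\fp$. So $T_x(F_\fp)\subset U_\fp$, and
the sum defining $P(x,z,\fb)$ runs over those
$g\in T_x(F)\backslash\cG/U^\fp$ with $g^{-1}xg\in\Omega^\fp(\fb)$.

At infinite level away from $\fp$, the point $[z,1]$ reduces to some
$\Gamma h\in\Gamma\backslash\cG$. By equivariance $[z,g]$ reduces to
$\Gamma hg$. As $T_x(F)\subset\cG$ fixes $[z,1]$, we have
$hT_x(F)h^{-1}\subset\Gamma$. In particular
\[
 h(1+x)h^{-1}=a\gamma,\qquad a\in(\A_f^\fp)^\times,\quad\gamma\in D^\times .
\]
Reduced traces give $2=a\tr(\gamma)$, so $a\in F^\times$. Hence $y=hxh^{-1}$
lies in $D^0$. The substitution $g\mapsto hg$ identifies the two sums.
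\end{proof}

\subsection{The ternary theta series}
Choose a square root $\zeta$ of $-\alpha\nu_0$ in the residue field of the
division algebra $D_\fp$. Let $\Omega'_\fp\subset D_\fp^0$ be the set of
integral elements with residue $\zeta$. Choose representatives $h_i$ for the
finite set $\Gamma\backslash\cG/U^\fp$. For $\nu\in F$, put
\begin{gather*}
 \Omega_i(\fb)=\Omega'_\fp\times h_i\Omega^\fp(\fb)h_i^{-1},\qquad
 m_i(\nu,\fb)=\#\{y\in D^0\cap\Omega_i(\fb):\nr(y)=\alpha\nu\},\\
 \theta(\nu,\fb)=\sum_im_i(\nu,\fb)\,\psi(h_i)\in M .
\end{gather*}
The number $m_i(\nu,\fb)$ vanishes unless $\nu\in\cN$ and $\nu\fb^2$ is
integral. If $\beta\in F^\times$ lies in $W_v$ for all $v\in S$, the map
$y\mapsto\beta y$ gives
\begin{equation}\label{eq:scaling}
 m_i(\nu\beta^2,\beta^{-1}\fb)=m_i(\nu,\fb).
\end{equation}

\begin{proposition}\label{prop:theta}
\begin{enumerate}
\item One has $\theta(\nu_0,\fb_0)\ne0$.
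\item If $\theta(\nu,\fb)\ne0$, then $E^{(\epsilon\nu)}$ has analytic rank $r$.
\item If $\fl\notin S$ and $\nu\in\cN$ is a unit at $\fl$, then
$\theta(\nu,\fl)=(a_\fl-\eta_\nu(\fl))\,\theta(\nu,\cO)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu\in\cN$. The elements of $D^0$ of norm $\alpha\nu$ form one
$D^\times$-conjugacy class, and each has residue $\pm\zeta$. Conjugation by
$\gamma$ preserves or reverses this sign according as $\ord_\fp\nr(\gamma)$ is
even or odd. So those in $\Omega'_\fp$ form one $\Gamma$-orbit, with stabilizers
$T_y(F)$. Counting $\Gamma$-orbits of pairs $(y,gU^\fp)$ in two ways gives
\[
 \theta(\nu,\fb)=\Theta(y,\fb)\qquad\text{for }y\in\Omega'_\fp .
\]
By \eqref{eq:psi}, $\Theta(y,\fb)=\Fr\theta(\nu,\fb)$ for the remaining $y$.
Lemma~\ref{lem:reduction} now shows that $\theta(\nu,\fb)\ne0$ exactly when the
reduction of $P(x,z,\fb)$ has even order, for any CM pair of index $\nu$. This
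proves (i).

The $2$-division cubic of $A$ stays irreducible over $K_\nu$, so all torsion
points of $A(K_\nu)$ have odd order. Thus (ii) follows from
Proposition~\ref{prop:heegner}.

The group $T_y(F)$ acts freely on $\cG/U^\fp$, so $\mathsf T_\fl$ is
self-adjoint for counting measure on the quotient. Pair the identity of
Lemma~\ref{lem:tree}(iii) with $\psi$, keeping the conditions at the other
places. This gives
$a_\fl\Theta(y,\cO)=\Theta(y,\fl)+\eta_\nu(\fl)\Theta(y,\cO)$, which is (iii).
\end{proof}

\part{Theta coefficients modulo two}

\section{The divided theta series}\label{sec:theta}
We replace $\theta$ by an integer-valued function that takes an odd value. We
then express its parity through Hecke eigenvalues of weight two
(Proposition~\ref{prop:spectral}).

\subsection{Division by a power of two}

\begin{lemma}\label{lem:divide}
Some $\Q$-linear combination $c(\nu,\fb)$ of the functions $m_i(\nu,\fb)$ is
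integer-valued and has the following properties.
\begin{enumerate}
\item Some value $c(\nu_1,\fb_1)$ is odd.
\item If $c(\nu,\fb)$ is odd, then $E^{(\epsilon\nu)}$ has analytic rank $r$.
\item If $\fl\notin S$ and $\nu$ is a unit at $\fl$, then
$c(\nu,\fl)\equiv(a_\fl+1)\,c(\nu,\cO)\pmod2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a homomorphism $\lambda:M\to\Z/2^N\Z$ that does not kill
$\theta(\nu_0,\fb_0)$, and lift each $\lambda(\psi(h_i))$ to an integer $n_i$.
Let $2^e$ be the largest power of two dividing all values of $\sum_in_im_i$.
Then $e<N$. Put $c=2^{-e}\sum_in_im_i$, so that
$2^ec\equiv\lambda\circ\theta\pmod{2^N}$. Part (i) holds by construction, and
the other parts follow from Proposition~\ref{prop:theta}.
\end{proof}

Fix $c,\nu_1,\fb_1$. Following Ono and Skinner, we multiply by a unary theta
series:
\begin{equation}\label{eq:b}
 b(\nu,\fb):=\sum_{a\in\fb^{-1}}c(\nu-a^2/\alpha,\fb)\equiv c(\nu,\fb)\pmod2 .
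\end{equation}
The congruence comes from pairing $a$ with $-a$.

Decompose $D=F\oplus D^0$. Let $\Psi$ be the combination, with coefficients
$2^{-e}n_i$, of the indicator functions of the sets
$\widehat\cO\oplus\Omega_i(\cO)\subset D\otimes\A_f$. If the finite idele
$\mathsf b$ generates $\fb$ and is trivial at the primes not occurring in $\fb$,
then
\begin{equation}\label{eq:quaternary}
 b(\nu,\fb)=\sum_{x\in D,\ \nr(x)=\alpha\nu}\Psi(\mathsf bx).
\end{equation}

Let $\vartheta$ be the theta function on $\SL_2(F)\backslash\SL_2(\A)$ attached
to the quadratic space $(D,\nr/\alpha)$, to $\Psi$ and to the standard Gaussian.
It is holomorphic of parallel weight two. At $v\notin S$, each summand of $\Psi$
is the indicator function of a maximal order, which is a self-dual lattice, and
the standard additive character is unramified. So $\vartheta$ is invariant under
the principal congruence subgroup of $\SL_2(\widehat\cO)$ of some level $\fM$
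whose support is $S$.

\subsection{An auxiliary modulus}
To extend $\vartheta$ to $\GL_2$ we need to control units. We use a variant of
a theorem of Chevalley.

\begin{lemma}\label{lem:chevalley}
Let $V\subset\cO^\times$ have finite index. There is a product $\fm$ of
degree-one primes, with distinct residue characteristics outside any given
finite set, such that every unit congruent to $1$ modulo $\fm$ lies in $V$.
\end{lemma}

\begin{proof}
Let $k$ be the index. By \cite[Th\'eor\`eme~1]{Ch} there is an ideal $\fm_0$
prime to $k$ such that all units congruent to $1$ modulo $\fm_0$ lie in $V$. For
a prime $\fr\nmid k$, let $V_\fr$ be the group of units whose order modulo $\fr$
is prime to $k$. An element of $\bigcap_{\fr\mid\fm_0}V_\fr$ has order prime to
$k$ modulo $\fm_0$, and so lies in $V$.

Fix $\fr\mid\fm_0$. Choose $j$ so that $k^{j-1}$ is divisible by the part of
$\N\fr-1$ supported on the primes dividing $k$. Let $\fr'$ have the same
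Frobenius class as $\fr$ in the field generated over $F$ by all $k^j$-th roots
of units. Then $\N\fr'\equiv\N\fr\pmod{k^j}$. At both primes, a unit therefore
has order prime to $k$ exactly when it is a $k^j$-th power residue. That
condition depends only on the Frobenius class, so $V_{\fr'}=V_\fr$. Chebotarev's
theorem supplies primes $\fr'$ of the required kind. Take $\fm$ to be their
product.
\end{proof}

Choose $\fm$ in this way so that
\begin{equation}\label{eq:units}
 \{u\in\cO^\times:u\equiv1\bmod\fm\}\subset
 \{u^2:u\in\cO^\times,\ u\equiv1\bmod\fM\}.
\end{equation}
We take it prime to $\nu_1$ and $\fb_1$, and with no residue characteristic
below $S$. Put $\fN=\fM\fm$.

At $\fp$ and at the primes dividing $\fm$, the completion of $F$ is a completion
of $\Q$. The residue characteristics of these primes are distinct and do not lie
below $S_0$. Hence there is $\mu\in\widehat\Z^\times$ whose image in $F_v$ is
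$\ell_0$ for $v\in S_0$, is $\nu_0$ for $v=\fp$, and is $\nu_1$ for $v\mid\fm$.
Since $\nu_1\in\cN$, Proposition~\ref{prop:aux}(i) gives
\begin{equation}\label{eq:mu}
 \nu_1\in\mu W_v^2\qquad\text{for every }v\mid\fN .
\end{equation}
Call $\nu\in F^\times$ \emph{admissible} if $\nu\gg0$ and
$\nu/\mu\in1+\fN\cO_v$ for every $v\mid\fN$.

\subsection{Expansion in eigenforms}
Fix an isomorphism $\C\simeq\overline\Q_2$. Given a continuous representation
$\rho_j:G_F\to\GL_2(\overline\Q_2)$ unramified outside $\fN$, define
multiplicative functions of ideals prime to $\fN$ by
\begin{equation}\label{eq:euler}
 \sum_{k\ge0}T_j(\fl^k)X^k=\det(1-X\rho_j(\Fr_\fl))^{-1},\qquad
 \omega_j(\fl^k)=\Bigl(\frac{\det\rho_j(\Fr_\fl)}{\N\fl}\Bigr)^k
 \quad(k\in\Z).
\end{equation}

\begin{proposition}\label{prop:spectral}
There are finitely many such $\rho_j$, and constants $w_j$, with the following
property. For integral $\fa$ and fractional $\fb$, both prime to $\fN$,
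\[
 \sum_jw_j\,\omega_j(\fb)^{-1}T_j(\fa)=
 \begin{cases}
 b(\nu,\fb)&\text{if $\fa=\nu\fb^2$ with $\nu$ admissible},\\
 0&\text{if there is no such $\nu$}.
 \end{cases}
\]
\end{proposition}

\begin{proof}
Let $K(\fN)\subset\GL_2(\widehat\cO)$ be the principal congruence subgroup. Put
\[
 \Phi(\gamma zgk)=\vartheta(g)\qquad
 (\gamma\in\GL_2(F),\ z\in F_\infty^\times,\ g\in\SL_2(F_\infty),\ k\in K(\fN)),
\]
and extend $\Phi$ by zero to $\GL_2(\A)$. To see that this is well defined, let
$\gamma\in\GL_2(F)$ have finite part in $K(\fN)$. By \eqref{eq:units},
$\det\gamma=u^2$ for a unit $u\equiv1\bmod\fM$. Then $u^{-1}\gamma$ lies in the
principal congruence subgroup of $\SL_2(\cO)$ of level $\fM$. The restriction of
$\vartheta$ to $\SL_2(F_\infty)$ is invariant under this group, and also under
$\{\pm1\}^n$ because the weight is even.

Thus $\Phi$ is a holomorphic Hilbert modular form of parallel weight two and
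level $K(\fN)$. By strong approximation it restricts to $\vartheta$ on
$\SL_2(\A)$. Write $\Phi=\sum_j\Phi_j$, where each $\Phi_j$ is an eigenform for
the centre and for the Hecke operators away from $\fN$. Each has a Galois
representation $\rho_j$ for which \eqref{eq:euler} gives its eigenvalues and
central character. For cusp forms this is \cite{Ca2,Ta}; for Eisenstein series
$\rho_j$ is a sum of two characters.

Let $\nu$ be admissible, with $\nu\fb^2$ integral. Compare $\nu$-th Fourier
coefficients at the finite component $\diag(\mathsf b,\mathsf b^{-1})$. The
space $(D,\nr/\alpha)$ has square discriminant, so the Weil representation sends
$\Psi(x)$ to $\N\fb^{-2}\Psi(\mathsf bx)$. By \eqref{eq:quaternary}, the
coefficient of $\vartheta$ is $\N\fb^{-2}b(\nu,\fb)$. The coefficient of
$\Phi_j$, in terms of its finite Whittaker function $\mathcal W_j$, is
\[
 \N(\nu)\,\mathcal W_j(\diag(\nu\mathsf b,\mathsf b^{-1}))
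 =\N(\nu)\,w_j\,\omega_j(\fb)^{-1}\frac{T_j(\nu\fb^2)}{\N(\nu\fb^2)} .
\]
Here $w_j$ is the value of $\mathcal W_j$ at the matrix equal to $\diag(\nu,1)$
at the primes dividing $\fN$ and to $1$ elsewhere. It is the same for all
admissible $\nu$. This proves the first case.

Finally, multiply the sum by the indicator function of the narrow ray class
modulo $\fN$ of the admissible elements, evaluated at $\fa\fb^{-2}$. This
indicator is a linear combination of ray class characters $\chi$. Multiplying
$\omega_j(\fb)^{-1}T_j(\fa)$ by $\chi(\fa\fb^{-2})$ amounts to replacing
$\rho_j$ by $\rho_j\otimes\chi$. The enlarged family satisfies both cases.
\end{proof}

\section{The Galois representation}\label{sec:galois}
Here we assemble the $\rho_j$ into one representation over a finite ring and
prove \eqref{eq:intro-relation}.

Put $t=(\tr\rho_j)_j$ and $d=(\det\rho_j)_j$. Let
$\TT\subset\prod_j\overline\Q_2$ be the $\Z_2$-algebra generated by their
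values. It is finite over $\Z_2$ and contains $T(\fa)=(T_j(\fa))_j$ and
$\omega(\fb)=(\omega_j(\fb))_j$. Put $\phi(x)=\sum_jw_jx_j$.

\begin{lemma}\label{lem:span}
The elements $T(\fa)$, with $\fa$ prime to $\fN$ and to any given non-zero
ideal, span $\TT$ over $\Z_2$. In particular $\phi(\TT)\subset\Z_2$.
\end{lemma}

\begin{proof}
The monomials in the elements $t(g)$ and $t(g)^2-d(g)$ span $\TT$. Modulo
$2\TT$, the functions $t$ and $d$ are locally constant. By Chebotarev's theorem,
the factors of such a monomial are congruent to elements $T(\fl)$ and
$T(\fl^2)$, for distinct primes $\fl$ outside any finite set. Nakayama's lemma
gives the first assertion, and Proposition~\ref{prop:spectral} gives the second.
\end{proof}

Let $\bar\phi$ be the reduction of $\phi$ modulo $2$, and put
\[
 R=\TT/I,\qquad I=\{x\in\TT:\bar\phi(x\TT)=0\}.
\]
This is a finite $\F_2$-algebra, and $\bar\phi$ descends to it. We keep the
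symbols $t,d,T,\omega$ for their images in $R$. Since $\N\fl$ is odd,
$\omega(\fl)=d(\Fr_\fl)$ in $R$.

\begin{proposition}\label{prop:galois}
In $R$ one has
\begin{equation}\label{eq:relation}
 t(g)^2=d(g)\tr\bar\rho(g)\qquad(g\in G_F).
\end{equation}
There is a continuous representation $\rho:G_F\to\GL_2(R)$, unramified outside
$\fN$, with trace $t$ and determinant $d$.
\end{proposition}

\begin{proof}
Let $\fl\nmid\fN$, and let $\fa$ be prime to $\fl\fN$. Then
\[
 \bar\phi\bigl(\omega(\fl)^{-1}T(\fl^2)T(\fa)\bigr)=(a_\fl+1)\,\bar\phi(T(\fa)).
\]
Indeed, if $\fa$ has an admissible generator, this is
Lemma~\ref{lem:divide}(iii), by \eqref{eq:b} and
Proposition~\ref{prop:spectral}. Otherwise both sides vanish. By
Lemma~\ref{lem:span}, $T(\fl^2)=(a_\fl+1)\omega(\fl)$ in $R$. Now
$T(\fl^2)=t(\Fr_\fl)^2-d(\Fr_\fl)$ and
$a_\fl\equiv\tr\bar\rho(\Fr_\fl)\pmod 2$. This gives \eqref{eq:relation} for
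Frobenius elements, and hence for all $g$.

Choose a commutator $g$ with $\bar\rho(g)$ of order three. Then $d(g)=1$ and
$t(g)^2=1$. In a reducible two-dimensional representation over a field of
characteristic two, every commutator has trace zero. So the residual
representation at each maximal ideal of $\TT$ containing $I$ is absolutely
irreducible. The localization of $\TT$ at such an ideal is a complete local ring
with finite residue field, and it contains the traces of the corresponding
factors of $\prod_j\rho_j$. By \cite[Th\'eor\`eme~2]{Ca3}, the product of those
factors is conjugate to a representation over this ring. Take the product over
these maximal ideals and reduce modulo $I$.
\end{proof}

\part{Twists by rational primes}

\section{Tensor induction}\label{sec:tensor}
This section contains the main step. We first isolate a ring of matrices acting
on a single factor of the tensor induction of $\rho$ (Lemma~\ref{lem:units}). We
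use it to describe the span of the traces at rational primes
(Proposition~\ref{prop:grading}), and then locate odd coefficients there
(Theorem~\ref{thm:primes}).

\subsection{Isolating one factor}
Choose representatives $\sigma_1=1,\sigma_2,\dots,\sigma_n$ for $G_\Q/G_F$. For
$h\in G_\Q$ write $h\sigma_i=\sigma_{h(i)}h_{[i]}$ with $h_{[i]}\in G_F$. The
tensor induction, or Asai representation, of $\rho$ acts on $(R^2)^{\otimes n}$
by
\[
 \As(h)(v_1\otimes\dots\otimes v_n)=v'_1\otimes\dots\otimes v'_n,
 \qquad v'_{h(i)}=\rho(h_{[i]})v_i .
\]
Let $\iota_i(x)$ denote the action of $x\in M_2(R)$ on the $i$-th factor.

Suppose that the permutation $i\mapsto h(i)$ has cycles of lengths
$f_1,\dots,f_s$. Choose an index $i_k$ in the $k$-th cycle, and call
$g_k=\sigma_{i_k}^{-1}h^{f_k}\sigma_{i_k}\in G_F$ the \emph{cycle elements} of
$h$. Computing the trace one cycle at a time gives
\begin{equation}\label{eq:trace}
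 \tr\bigl(\As(h)\,\iota_{i_1}(x_1)\cdots\iota_{i_s}(x_s)\bigr)
 =\prod_{k=1}^s\tr(\rho(g_k)x_k).
\end{equation}
For a rational prime $\ell\nmid\N\fN$, the cycle elements of $\Fr_\ell$ are
Frobenius elements at the primes of $F$ above $\ell$. Hence
\begin{equation}\label{eq:asai}
 \tr\As(\Fr_\ell)=T(\ell\cO).
\end{equation}

Put $m=\N\fm$. Let $H$ be the absolute Galois group of
$\widetilde F(\zeta_m)$, a normal subgroup of $G_\Q$. The primes dividing $m$
are unramified in the Galois closure of $F(E[2])$, so this closure is linearly
disjoint from $\Q(\zeta_m)$. Hypothesis (a) therefore implies that
\begin{equation}\label{eq:onto}
 H\longrightarrow S_3^n,\qquad u\longmapsto(\bar\rho(u_{[i]}))_i,
\end{equation}
is surjective. Let $\mathcal E$ be the $\F_2$-span of $\As(H)$, and put
\[
 \Lambda=\{x\in M_2(R):\iota_1(x)\in\mathcal E\}.
\]
Both are finite rings. They need not be $R$-modules.

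\begin{lemma}\label{lem:units}
\begin{enumerate}
\item The group $\rho(G_F)$ normalizes $\Lambda$, and
$\iota_i(\Lambda)\subset\mathcal E$ for every $i$.
\item The ring $\Lambda$ contains a full system of $2\times2$ matrix units.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H$ is normal, $\mathcal E$ is stable under conjugation by $\As(G_\Q)$.
Moreover
\[
 \As(h)\,\iota_1(x)\As(h)^{-1}
 =\iota_{h(1)}\bigl(\rho(h_{[1]})\,x\,\rho(h_{[1]})^{-1}\bigr).
\]
Taking $h\in G_F$, and then $h=\sigma_i$, proves (i).

If $\bar\rho(g)$ has order three, then $t(g)^2=d(g)$ by \eqref{eq:relation}. The
Cayley--Hamilton identity gives
\[
 \rho(g)^3=(t(g)^2-d(g))\rho(g)-t(g)d(g)=-t(g)d(g),
\]
which is a scalar. Given a transposition in $S_3$, use \eqref{eq:onto} to choose
$u\in H$ whose first component is that transposition and whose other components
have order three. Then $\As(u^3)=\iota_1(a\rho(u^3))$ for some $a\in R^\times$,
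and $\bar\rho(u^3)$ is the same transposition. Thus $\Lambda$ contains
\[
 x=a\rho(g),\qquad x'=a'\rho(g'),
\]
where $a,a'\in R^\times$ and $\bar\rho(g),\bar\rho(g')$ are distinct
transpositions. By \eqref{eq:relation}, the trace of $xx'x^{-1}x'^{-1}$ has
square $1$.

Let $k$ be a residue field of $R$, and let $\Lambda_k$ be the image of $\Lambda$
in $M_2(k)$. The images of $x$ and $x'$ have no common eigenvector over
$\bar k$, since their commutator has non-zero trace. By Burnside's theorem,
$\Lambda_k$ spans $M_2(k)$ over $k$. Hence $\Lambda_k$ is a finite prime ring,
that is, a matrix ring over a finite field. It is not commutative, and it has at
most two non-zero orthogonal idempotents, so the matrices have size two.

The image of $\Lambda$ in $\prod_kM_2(k)$ is a subdirect product of these simple
rings, so it is isomorphic to a product of some of them. It therefore contains a
full system of $2\times2$ matrix units. The kernel of the map from $\Lambda$ is
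nilpotent, and matrix units lift modulo a nilpotent ideal.
\end{proof}

\subsection{The span of the traces}
For additive subgroups $X,Y\subset R$, write $XY$ for the additive span of the
products.

\begin{proposition}\label{prop:grading}
There are additive subgroups $R_g\subset R$, for $g\in G_F$, which depend only
on $\rho(g)$ and satisfy the following.
\begin{enumerate}
\item $R_gR_{g'}=R_{gg'}$, and $1\in R_1$, $t(g)\in R_g$, $d(g)\in R_{g^2}$.
\item If $h\in G_\Q$ has cycle elements $g_1,\dots,g_s$, then
$R_{g_1\cdots g_s}$ lies in the $\F_2$-span of the elements $\tr\As(hu)$ with
$u\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a change of basis in $R^2$, the matrix units in $\Lambda$ are the standard
ones. The additive group $\rho(g)\Lambda=\Lambda\rho(g)$ is stable under
multiplication by them on both sides. So it consists of all matrices with
entries in some additive subgroup $R_g\subset R$. In particular the entries of
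$\rho(g)$ lie in $R_g$. Part (i) now follows from
$\rho(g)\Lambda\cdot\rho(g')\Lambda=\rho(gg')\Lambda$.

For (ii), let each $x_k$ range over $\Lambda$ in \eqref{eq:trace}. The $k$-th
factor on the right ranges over $R_{g_k}$, so the right sides span
$R_{g_1\cdots g_s}$. By Lemma~\ref{lem:units}(i), the left sides lie in
$\tr(\As(h)\mathcal E)$.
\end{proof}

\subsection{Odd coefficients at rational primes}

\begin{theorem}\label{thm:primes}
For a set of rational primes $\ell$ of positive density, $c(\nu,\cO)$ is odd for
some $\nu\in\ell\,\cO^{\times2}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:grading}(i), the map $g\mapsto R_g$ is a continuous
homomorphism onto a finite abelian group. It is unramified outside $\fN$. By
class field theory it factors through the narrow ray class group modulo
$\fN^j$, for some $j\ge1$. Write $R_\fa$ for its value on a fractional ideal
$\fa$ prime to $\fN$. The recursion defined by \eqref{eq:euler} gives
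$T(\fa)\in R_\fa$ for integral $\fa$, and we also have
$\omega(\fb)^{-1}\in R_{\fb^{-2}}$.

By \eqref{eq:mu} and weak approximation, there is $\beta\in F^\times$, lying in
$W_v$ for all $v\mid\fN$, such that $\nu_2=\nu_1\beta^2$ is congruent to $\mu$
modulo $\fN^j$. Put $\fb_2=\beta^{-1}\fb_1$. By \eqref{eq:scaling},
$c(\nu_2,\fb_2)$ is odd. Proposition~\ref{prop:spectral} and \eqref{eq:b} give
\[
 \bar\phi\bigl(\omega(\fb_2)^{-1}T(\nu_2\fb_2^2)\bigr)=1 .
\]
Thus $\bar\phi$ does not vanish on $R_{\nu_2\cO}$.

Since $\mu\in\widehat\Z^\times$, Dirichlet's theorem gives a rational prime
$\ell_1\equiv\mu\pmod{\fN^j}$. Then $R_{\ell_1\cO}=R_{\nu_2\cO}$. Apply
Proposition~\ref{prop:grading}(ii) to $h=\Fr_{\ell_1}$. It gives $u\in H$ with
\[
 \bar\phi(\tr\As(hu))=1 .
\]

Let $\ell\nmid\N\fN$ be any prime whose Frobenius is conjugate to $hu$ in the
compositum of $\Q(\zeta_m)$ with the field cut out by $\As$. These primes have
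positive density. They satisfy $\ell\equiv\ell_1\pmod m$, and
$\bar\phi(T(\ell\cO))=1$ by \eqref{eq:asai}. By
Proposition~\ref{prop:spectral} and \eqref{eq:b}, the ideal $\ell\cO$ has an
admissible generator $\nu$, and $c(\nu,\cO)$ is odd. The unit $\nu/\ell$ is
congruent to $1$ modulo $\fm$, so it is a square by \eqref{eq:units}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
We first give a local criterion for (a) and (b), which also serves for the
density statement.

\subsection{A criterion on the discriminant}

\begin{lemma}\label{lem:criterion}
Let $E/F$ have an integral Weierstrass equation of discriminant $\Delta$.
Suppose that $E(F)[2]=0$, and that some odd prime $q$ unramified in $F$ divides
the norm of $\Delta$ exactly once. Then $E$ satisfies \textup{(a)} and
\textup{(b)}.
\end{lemma}

\begin{proof}
Exactly one prime $\mathfrak q$ above $q$ divides $\Delta$. It has degree one,
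and $\ord_{\mathfrak q}\Delta=1$. So $E$ has reduction of type $I_1$ at
$\mathfrak q$ and good reduction at the other primes above $q$. Thus $q$ divides
$\N\fn$ exactly once, which gives (b).

By Tate's uniformization, inertia at $\mathfrak q$ acts on $E[2]$ through a
transposition. Since $E[2]$ is irreducible, $\bar\rho$ is surjective. The
inertia groups above $\mathfrak q$ generate a normal subgroup $J$ of $G_F$ with
$\bar\rho(J)=S_3$. It lies in $G_{\widetilde F}$, since $q$ is unramified in
$F$.

As $F_{\mathfrak q}=\Q_q$, an element $\sigma\in G_\Q\setminus G_F$ carries each
place of $\overline\Q$ above $\mathfrak q$ to a place above a different prime of
$F$. Hence $\bar\rho(\sigma J\sigma^{-1})=1$. The group $\sigma_iJ\sigma_i^{-1}$
therefore maps onto the $i$-th factor of $S_3^n$ and trivially to the others.
This gives (a).
\end{proof}

\subsection{Ranks and density}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
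Combine Theorem~\ref{thm:primes} with Lemma~\ref{lem:divide}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weil}]
The curve $E^{(\epsilon\ell)}$ has no complex multiplication. Being a quadratic
twist of $A$, it is parametrized by a Shimura curve. For such curves of analytic
rank at most one, the Mordell--Weil rank equals the analytic rank and the
Tate--Shafarevich group is finite. This is the Gross--Zagier--Kolyvagin theorem
over totally real fields \cite{KL,Zh,Ne,YZZ}.

Take $r=1$. Then $\mathcal A^{(\epsilon\ell)}(\Q)=E^{(\epsilon\ell)}(F)$
contains a point of infinite order. As $\ell$ varies, these points lie in
distinct eigenspaces for the Galois action on $\mathcal A(\Qab)\otimes\Q$, so
they are independent.

By (a), $\mathcal A[2]$ is a sum of $n$ pairwise non-isomorphic simple
$G_{\widetilde F}$-modules, which $G_\Q$ permutes transitively. Hence
$\mathcal A$ and its quadratic twists are $\Q$-simple. A point of infinite order
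therefore generates a Zariski dense subgroup of $\mathcal A^{(\epsilon\ell)}$.
Its image in $\mathcal A^{(\epsilon\ell)}/\{\pm1\}=\mathcal A/\{\pm1\}$ is
dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FJ}]
The points just constructed lie in $E(F(\sqrt{\epsilon\ell}))$ and belong to
infinitely many distinct characters of $\Gal(F\Qab/F)$. This proves
\eqref{eq:FJ}.

By \cite[Theorem~5]{FLS}, the non-modular elliptic curves over $F$ have only
finitely many $j$-invariants, so they have density zero. The pairs $(a,b)$ are
equidistributed modulo every fixed ideal. Let $q\ge5$ split completely in $F$.
The cubic $x^3+ax+b$ is irreducible modulo a chosen prime above $q$ with
probability $(q^2-1)/(3q^2)$. The prime $q$ divides the norm of the discriminant
exactly once with probability
\[
 n\,\frac{(q-1)^2}{q^3}\Bigl(1-\frac1q\Bigr)^{n-1}.
\]
For each of these two conditions, the events at finitely many different $q$ are
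independent, and the sum of the probabilities over all $q$ diverges. So each
condition holds for some $q$ on a set of density one. Lemma~\ref{lem:criterion}
completes the proof.
\end{proof}

\appendix

\section{An example over $\Q(\zeta_{11})^+$}
Let $\xi=\zeta_{11}+\zeta_{11}^{-1}$, a root of $X^5+X^4-4X^3-3X^2+3X+1$, and
put $F=\Q(\xi)$. The curve \eqref{eq:example} is modular, because every elliptic
curve over a real abelian field unramified at $3$, $5$ and $7$ is modular
\cite{Yo}.

Its $2$-division polynomial is $4x^3+4\xi x+1$. At the prime $2$, which is
unramified in $F$, all three roots have valuation $-2/3$. Hence $E(F)[2]=0$.

The discriminant is
\[
 \Delta=-64\xi^3-27=-(4\xi+3)(16\xi^2-12\xi+9),
\]
and $4\xi+3$ has norm $1199=11\cdot109$. Modulo $109$, the roots of the minimal
polynomial of $\xi$ are $19,32,41,44,81$, while those of $16X^2-12X+9$ are $48$
and $89$. So $109$ divides the norm of $\Delta$ exactly once. By
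Lemma~\ref{lem:criterion} and Theorem~\ref{thm:FJ}, the curve has infinite rank
over $\Qab$.

\end{document}
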